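\documentclass[11pt]{article}
\usepackage{fullpage,enumitem,natbib,hyperref}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{algorithm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\III}{\mathcal{I}}
\newcommand{\KKK}{\mathcal{K}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}

\title{Composing Private Measurements:\\ Nearly Tight Bounds for Adaptive Queries on Quantum Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A classical database of $n$ records can answer roughly $n^2$ adaptively chosen counting queries under differential privacy, because private mechanisms compose. When the records are quantum states, every answer changes the database, and the composition argument breaks down. \citet{AR19} asked whether private measurements can be composed without losing accuracy or privacy. For records of unbounded dimension, the known approaches support only $O(n)$ queries.

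We show that composition is impossible for general private measurements, however they are implemented. For counting queries, we give an implementation that obeys both basic and advanced composition, even on entangled databases. As a result, $\tilde O\bigl(\min\{\sqrt k,\sqrt{\log d}/\alpha\}\cdot(\frac1{\eps\alpha}+\frac1{\alpha^2})\bigr)$ unentangled records of dimension $d$ suffice to answer $k$ adaptive queries with error $\alpha$ under $(\eps,\delta)$-differential privacy. Both branches of this bound match known lower bounds up to logarithmic factors.
\end{abstract}

\section{Introduction}

Much of the usefulness of differential privacy (DP) \citep{DworkMNS06} comes from composition. Running $k$ mechanisms, each $\eps_0$-private, on one database costs at most $k\eps_0$ in privacy, and only about $\eps_0\sqrt k$ if a negligible failure probability is allowed \citep{DworkRV10}. The standard algorithms for private query release and private optimization rest on this fact. Its proof takes for granted that answering a query leaves the data unchanged. \citet{AR19} studied databases whose records are quantum states, where this is no longer true. We determine here how much of composition survives in their model.

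The model is the following interaction between an analyst $\AAA$ and a mechanism $\MMM$.

\begin{enumerate}[itemsep=1pt,topsep=2pt]
\item $\MMM$ receives a single copy of a state $\rho$ on $n$ registers, each of dimension $d$. We call $\rho$ a \emph{product database} if $\rho=\rho_1\otimes\dots\otimes\rho_n$. The states $\rho_i$ may be mixed and may differ.
\item For $t=1,\dots,k$:
\begin{enumerate}
\item Having seen the earlier answers, $\AAA$ describes a \emph{counting query}, which is a $d\times d$ matrix $0\preceq A_t\preceq I$.
\item $\MMM$ acts on the registers and returns a number $a_t$.
\end{enumerate}
\end{enumerate}

The mechanism is \emph{$(\alpha,\beta)$-accurate} if, for every product database and every analyst, with probability at least $1-\beta$ all answers satisfy $|a_t-\frac1n\sum_i\tr(A_t\rho_i)|\le\alpha$. It is \emph{$(\eps,\delta)$-DP} if changing one register changes the law of the transcript only in the usual limited sense (Definition~\ref{def:dp}). As always, $\delta$ should be thought of as negligible.

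\begin{question}\label{q:rate}
How many registers are needed to answer $k$ adaptively chosen counting queries privately and accurately?
\end{question}

For classical records and constant $\alpha$, the answer is $\tilde\Theta(\min\{\sqrt k,\sqrt{\log d}\}/\eps)$ \citep{DworkRV10,HR10,BUV14}. To see what can go wrong once the data may change, consider a procedure that outputs nothing, but copies the first record onto all the others. It is perfectly private. Yet the next noisy count reveals the first record. Classically one would never implement a mechanism this way. A measurement of a count, however, necessarily lets the registers interact, so some information about each record flows into the others. This led to the following open problem.

\begin{question}[\citealp{AR19}]\label{q:comp}
Can private measurements be composed so that both accuracy and a multiplicative privacy guarantee are preserved? Is there a method, possibly not black-box, that works even when the measurements are not gentle?
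\end{question}

Two ways around the difficulty have been used.

\begin{enumerate}[topsep=2pt]
\item \textbf{Never measure a register twice.} Private channels compose when they act on separate inputs \citep{ZY17,HRF23,AN26}. One can therefore spend a fresh block of registers on every query. This supports $O(n)$ queries.
\item \textbf{Keep the entire state nearly intact.} An interaction that is \emph{gentle}, meaning that it hardly moves the joint state of all $n$ registers, is also private. In this way \citet{AR19} obtained a version of private multiplicative weights for product databases, with $\tilde O(\log^2k\,\log^2d/(\eps^2\alpha^8))$ registers. Gentleness is much stronger than privacy. One noisy count of constant relative error can already reduce the fidelity by order $1/n$, so composing noisy counts gently also stops at $O(n)$ queries.
\end{enumerate}

Without privacy, and for identical records, the task is online shadow tomography. There \citet{COPW26} recently obtained the bounds $O(\sqrt k/\alpha^2)$ and $O(\log k\sqrt{\log d}/\alpha^3)$, following an offline algorithm of \citet{Sinha25}. Their analysis controls the average damage to a register, and gives no privacy guarantee with small $\delta$. Running their algorithm on disjoint blocks and aggregating privately needs $\sqrt k$ blocks of size $\sqrt k$. Thus, to our knowledge, no private mechanism has answered superlinearly many adaptive queries in unbounded dimension.

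\subsection{Our results}

\subsubsection{An impossibility result for general measurements}

For arbitrary private measurements, the answer to Question~\ref{q:comp} is negative. This is so even when the whole sequence of measurements can be performed gently.

\begin{theorem}[informal]
There is a family of sequences of $O(n^{1/3})$ measurements, each $\frac1n$-DP, with the following property. Any online mechanism that reproduces their outcomes faithfully, as their textbook implementation does, and that is $(\eps,n^{-2})$-DP, has $\eps=\Omega(n^{1/3}/\log n)$.
\end{theorem}

Basic composition would have given $\eps=O(n^{-2/3})$ with $\delta=0$.

\subsubsection{A composition theorem and nearly optimal query release}

For counting queries the answer is positive. We call a measurement of a count \emph{masked} if secret classical noise is added to the count before it is coupled to the measuring device (Definition~\ref{def:masked}).

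\begin{theorem}[informal]\label{thm:intro-comp}
Consider $k$ adaptively chosen masked measurements, each with noise $\mathrm{Lap}(1/\eps_0)$. Their composition is $(k\eps_0,0)$-DP. It is also $(\eps,\delta)$-DP for $\eps=2\eps_0\sqrt{k\ln(3/\delta)}$, provided that $\eps\le1$. Both statements hold for entangled databases, and regardless of how much the measurements disturb the state.
\end{theorem}

This lets us answer Question~\ref{q:rate}. From here on, $\tilde O$ hides factors polylogarithmic in $k/(\beta\delta)$.

\begin{theorem}[informal]\label{thm:intro-rate}
There are $(\alpha,\beta)$-accurate, $(\eps,\delta)$-DP mechanisms for $k$ adaptive counting queries with
\[
n=\tilde O\left(\frac{\sqrt k}{\eps\alpha}+\frac{\sqrt k}{\alpha^2}\right)
\qquad\text{and}\qquad
n=\tilde O\left(\frac{\sqrt{\log d}}{\eps\alpha^2}+\frac{\sqrt{\log d}}{\alpha^3}\right).
\]
The first mechanism is private on all databases. The second is private on product databases.
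\end{theorem}

In particular, for constant accuracy, $n$ quantum records support $\tilde\Omega(\eps^2n^2)$ private queries, just as classical records do. Each of the four terms is necessary up to logarithmic factors. This follows from known classical lower bounds, in their respective parameter ranges (Appendix~\ref{app:lower}).

We do not determine the logarithmic factors. The terms containing $\eps$ carry the same logarithms as the classical Gaussian and multiplicative weights mechanisms. The last term carries a factor of at most $\log^{3.5}(k/\beta\delta)$. So our second mechanism improves on \citet{AR19} in $d$, $\alpha$ and $\eps$, but has a larger power of $\log k$.

\subsubsection{Technical overview of the negative result (informal)}

We force every implementation to perform the copying from the example above. Let $H$ be the operator that XORs the first record $x$ into all other records. When those records are in the Hadamard basis, $H$ is a parity, and a faithful mechanism must report this parity with a small advantage. When they are in the standard basis, the same advantage is an off-diagonal matrix entry between the database and its shift by $x$. Such an entry forces the transcripts on these two databases to overlap. We then read the other records using noisy counts. The reading is rarely wrong, so the overlap must come from runs in which it is shifted by exactly $x$. Those runs reveal $x$. Parities were already used as an obstacle to accuracy by \citet{AR19}, and extracting $x$ by phase kickback goes back to \citet{CDNT98}.

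\subsubsection{Technical overview of the positive results (informal)}

Our starting point is the analysis by \citet{RCS25} of noise addition on correlated classical data, in the concentrated queries model of \citet{BF16}. They compare the real mechanism with an imaginary oracle mechanism, by way of a hybrid. We take two ideas from their proof. First, advanced composition does not need a pair of fixed neighboring datasets. It only needs two experiments whose answers differ by a bounded shift in every round. Second, a hybrid may consult the true means of the queries, as long as concentration makes it agree with the real mechanism. They use these ideas to prove accuracy under correlation. We use them to prove privacy under entanglement.

\begin{itemize}[topsep=2pt]
\item \textbf{The oracle mechanism} discards the protected register and counts it as $\frac12$. From the viewpoint of the other registers, the real mechanism differs from the oracle only by a bounded shift of the secret noise. The difficulty is that this shift is entangled with those registers, and that the shifts in different rounds do not commute. So we cannot condition on them. Instead we track a quantum R\'enyi divergence between the two states of the other registers. The Lieb--Thirring inequality shows that an entangled shift costs essentially no more than the worst fixed shift.
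\item \textbf{The hybrid mechanism} is used to answer many threshold queries while paying only for the positive answers. It knows the true means, and uses them to skip every measurement whose outcome is a foregone conclusion. It performs few measurements, so it is private by Theorem~\ref{thm:intro-comp}. For the same reason it causes little damage, and the queries stay concentrated. Concentration in turn shows that the skipped measurements would have done almost nothing.
\end{itemize}

Several other ingredients are borrowed. One direction of our R\'enyi bound is close to the chain rule of \citet{MFSR22}; privacy requires both directions. Charging borderline rounds to positive answers is due to \citet{HR10}, and \citet{AR19} also analyze their algorithm through hybrid executions. Weak measurements of counts were used by \citet{AR19}, \citet{Sinha25} and \citet{COPW26}. The last of these works measures damage by counting excited registers, after \citet{Pickl11}. We extend that method to obtain exponential tails.

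\section{Preliminaries}

Registers are finite-dimensional. We write $A^{(i)}$ for $A$ acting on register $i$. The \emph{count} of a query is $S_A=\sum_iA^{(i)}$, and its \emph{true mean} is $\mu_A=\tr(S_A\rho)$, where $\rho$ is the initial database. A measurement (POVM) is a finite family $E_y\succeq0$ with $\sum_yE_y=I$. Its \emph{textbook implementation} maps $\omega$ to $\sqrt{E_y}\,\omega\sqrt{E_y}$ on outcome $y$. A mechanism may keep quantum memory, but it communicates classically. For a fixed analyst, the law of the transcript is given by a POVM on $\rho$. By averaging over the analyst's coins, it suffices to consider deterministic analysts.

\begin{definition}\label{def:dp}
Databases $\rho,\rho'$ are \emph{neighbors} if $\tr_i\rho=\tr_i\rho'$ for some $i$. A mechanism is \emph{$(\eps,\delta)$-DP} if $\Pr_\rho[\mathcal E]\le e^\eps\Pr_{\rho'}[\mathcal E]+\delta$ for all analysts, all neighbors, and all sets $\mathcal E$ of transcripts. It is \emph{DP on product databases} if this holds whenever both neighbors are product databases. A POVM is \emph{$\eps_0$-DP} if its outcome is $(\eps_0,0)$-DP.
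\end{definition}

\paragraph{R\'enyi divergence.} For $\lambda>1$ put $r=1-1/\lambda$. For $\omega,\sigma\succeq0$, define
\[
Q_\lambda(\omega\|\sigma)=\tr\bigl[(\sigma^{-r/2}\omega\,\sigma^{-r/2})^\lambda\bigr]=\tr\bigl[(\omega^{1/2}\sigma^{-r}\omega^{1/2})^\lambda\bigr]
\]
if the support of $\omega$ lies in that of $\sigma$, and $Q_\lambda(\omega\|\sigma)=\infty$ otherwise. This quantity is additive over direct sums.

\begin{fact}[\citealp{FL13,Beigi13}]\label{fact:dpi}
$Q_\lambda$ is jointly convex, and it does not increase when the same quantum channel is applied to both arguments.
\end{fact}

\begin{fact}[Lieb--Thirring; see \citealp{Araki90}]\label{fact:lt}
If $\Lambda,G\succeq0$ and $\lambda\ge1$, then $\tr[(\Lambda^{1/2}G\Lambda^{1/2})^\lambda]\le\tr(\Lambda^\lambda G^\lambda)$.
\end{fact}

\begin{fact}[Gentle measurement; \citealp{Winter99,ON07}]\label{fact:gentle}
If $0\preceq E\preceq I$ and $\omega\succeq0$, then $\|\sqrt E\omega\sqrt E-\omega\|_1\le2\sqrt{\tr\omega\cdot\tr((I-E)\omega)}$.
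\end{fact}

\paragraph{Noise.} A positive density $p$ on $\R$ is an \emph{$\eps_0$-noise} if $\ln p$ is $\eps_0$-Lipschitz, or if $p$ is Gaussian with standard deviation $1/\eps_0$. Put $\ell_a(\zeta)=p(\zeta-a)/p(\zeta)$. Then
\begin{equation}\label{eq:noise}
\int p(\zeta)\,\ell_a(\zeta)^{\pm\lambda}\,d\zeta\le\kappa:=e^{\lambda(\lambda+1)\eps_0^2/8}\qquad\text{for }|a|\le\tfrac12,\ \lambda>1.
\end{equation}
For Gaussians this is a direct computation. In the Lipschitz case it follows from a result of \citet{BS16}: densities with $|\ln(f/g)|\le c$ satisfy $\int f^\nu g^{1-\nu}\le e^{\nu(\nu-1)c^2/2}$ for all $\nu>1$. Take $c=\eps_0/2$ and $\nu\in\{\lambda,\lambda+1\}$.

\section{An impossibility result for general measurements}\label{sec:negative}

In this section the analyst submits arbitrary POVMs, one at a time. We ask for correct outcomes only from measurements that need not disturb the database at all.

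\begin{definition}
A mechanism is \emph{$\gamma$-faithful} on a list of POVMs if the following holds for every pure product database $\psi$. Consider the POVMs in the list whose elements all have $\psi$ as an eigenvector. The joint law of the answers to these POVMs is within total variation distance $\gamma$ of the law obtained by applying each of them to a fresh copy of $\psi$.
\end{definition}

\paragraph{Parameters and measurements.} Let $n\ge2$, $\eps_0\le1/n$, $s=\eps_0\sqrt k\le1$ and $\gamma=s/100$. Each register consists of $m$ qubits, where
\begin{equation}\label{eq:m}
m\exp\bigl(-\lfloor k/m\rfloor\,\eps_0^2n^2/128\bigr)\le\gamma.
\end{equation}
Write standard basis states as $\ket{x,v}$, where $x\in\{0,1\}^m$ is the first record and $v$ lists the others. Let $v\oplus x$ denote the result of XORing $x$ into every record of $v$. Define the Hermitian unitary $H\ket{x,v}=\ket{x,v\oplus x}$. For a mask $u\in(\{0,1\}^m)^{n-1}$ and $j\in[m]$, let
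\[
E_\pm=\frac12\Bigl(I\pm\frac{\eps_0}3H\Bigr),\qquad
F^{u,j}_\pm=\frac12\Bigl(I\pm\frac{\eps_0}4\sum_{i=2}^n(-1)^{u_{ij}}Z_{ij}\Bigr),
\]
where $Z_{ij}$ is the Pauli $Z$ operator on qubit $j$ of register $i$. The list $\LLL_u$ consists of $k$ copies of $E$, followed by $\lfloor k/m\rfloor$ copies of $F^{u,j}$ for each $j$.

\begin{lemma}
Every POVM in $\LLL_u$ is $\eps_0$-DP. The textbook implementation is $(s^2/18)$-faithful on $\LLL_u$. In particular, it is $\gamma$-faithful when $s\le1/6$.
\end{lemma}

\begin{proof}
Every outcome has probability at least $\frac13$ on every state. Between neighbors, this probability changes by at most $\eps_0/3$. This proves privacy.

If $\psi$ is an eigenvector of $H$, the first $k$ measurements leave it unchanged and have the ideal law. Otherwise their outcomes are ignored. Averaged over its outcome, each of them applies $H$ with probability $\frac12(1-\sqrt{1-\eps_0^2/9})\le\eps_0^2/18$, and otherwise does nothing. The remaining measurements commute. We may therefore perform first those having $\psi$ as an eigenvector, and on $\psi$ these have the ideal law.
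\end{proof}

\paragraph{Analysis of the attack.} Fix a mechanism that is $\gamma$-faithful on every $\LLL_u$. From its first $k$ answers $y_t\in\{\pm1\}$, compute $c=\sin(k^{-1/2}\sum_{t\le k}y_t)$. Let $C$ be the Hermitian operator with $\E[c]=\tr(C\rho)$ for all $\rho$. Since the mechanism is online, $C$ does not depend on $u$.

\begin{lemma}\label{lem:offdiag}
For every $x$, and uniformly random $v$, we have $\E_v\bra{x,v}C\ket{x,v\oplus x}\ge s/8-2\gamma$.
\end{lemma}

\begin{proof}
The left side equals $2^{-m(n-1)}\tr\bigl(CH(\ket x\bra x\otimes I)\bigr)$. Evaluate this trace in the Hadamard basis of registers $2,\dots,n$. Each basis vector is a product database and an eigenvector of $H$, say with eigenvalue $h\in\{\pm1\}$. So the left side is the average of $h\,\E[c]$ over these databases.

Under the ideal law, the $y_t$ are independent with mean $h\eps_0/3$. With $\theta=k^{-1/2}$, this gives
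\[
h\,\E[c]=\operatorname{Im}\bigl(\cos\theta+\mathrm i\tfrac{\eps_0}3\sin\theta\bigr)^k.
\]
This power has modulus at least $(1-\frac1{2k})^k\ge\frac12$. Its argument is $k\arctan(\frac{\eps_0}3\tan\theta)$, which lies in $[0.3s,0.52s]$. Its imaginary part is therefore at least $s/8$. Passing from the ideal law to the mechanism changes $\E[c]$ by at most $2\gamma$.
\end{proof}

\begin{theorem}\label{thm:negative}
If a mechanism is $\gamma$-faithful on every $\LLL_u$ and is $(\eps,\delta)$-DP on product databases, then $e^\eps2^{-m}+\delta\ge s^2/600$.
\end{theorem}

\begin{proof}
Run $\LLL_u$ on the database $\ket{x,u\oplus z}$, where $z\in\{0,1\}^m$. The ideal outcome of $F^{u,j}$ has mean $(-1)^{z_j}\eps_0(n-1)/4$, whose absolute value is at least $\eps_0n/8$. Let $\hat z$ be the estimate of $z$ by majority votes, and let $P_{x,u,z}$ be its law. By Hoeffding's inequality, \eqref{eq:m} and faithfulness,
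\begin{equation}\label{eq:read}
P_{x,u,z}(z)\ge1-2\gamma.
\end{equation}

Fix $x\ne0$. Let $\{G_\tau\}$ be the POVM describing the transcript $\tau$ on the list $\LLL_u$, so that $C=\sum_\tau c(\tau)G_\tau$. Apply Cauchy--Schwarz to each $G_\tau$, and again to the sum over transcripts with a given value of $\hat z$. Since $|c|\le1$, we obtain
\begin{align*}
|\bra{x,u\oplus z}C\ket{x,u\oplus z\oplus x}|
&\le\sum_{z'}\sqrt{P_{x,u,z}(z')\,P_{x,u,z\oplus x}(z')}\\
&\le\sqrt{P_{x,u,z}(z\oplus x)}+\sqrt{P_{x,u,z\oplus x}(z)}+2\gamma.
\end{align*}
In the last step, the terms with $z'\notin\{z,z\oplus x\}$ were bounded using Cauchy--Schwarz and \eqref{eq:read}.

Average over uniform $u$ and $z$, and put $p_x=\E_{u,z}P_{x,u,z}(z\oplus x)$. Each square root has average at most $\sqrt{p_x}$. By Lemma~\ref{lem:offdiag}, $2\sqrt{p_x}\ge s/8-4\gamma$, and so $p_x\ge s^2/600$ for every $x\ne0$.

On the other hand, \eqref{eq:read} gives $\sum_{x\ne0}\E_{u,z}P_{0,u,z}(z\oplus x)\le2\gamma\le\frac12$. Hence some term of this sum is at most $2^{-m}$. The databases $\ket{x,u\oplus z}$ and $\ket{0,u\oplus z}$ are neighbors, so for this $x$ privacy gives $p_x\le e^\eps2^{-m}+\delta$.
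\end{proof}

For large $n$, the choice $\eps_0=1/n$, $k=\lceil n^{1/3}\rceil$ and $m=\lfloor k/(400\ln n)\rfloor$ satisfies \eqref{eq:m} and has $s^2\ge n^{-5/3}$. This yields the informal statement in the introduction.

\section{A composition theorem for counting queries}\label{sec:positive}

\subsection{Setup and definitions}

A \emph{pointer} consists of a measurable curve $\Phi:\R\to\KKK$ of unit vectors in a separable real Hilbert space, together with a finite projective measurement $\{\Pi_y\}$ on $\KKK$. For a Hermitian operator $B$ with spectral decomposition $\sum_xxP_x$, define
\[
V_B=\sum_x\Phi(x)\otimes P_x,\qquad
\III^B_y(\omega)=\tr_\KKK\bigl[(\Pi_y\otimes I)\,V_B\,\omega\,V_B^\dagger\bigr].
\]
The isometry $V_B$ couples the pointer to $B$, and $\III_y^B(\omega)$ is the unnormalized state after the pointer is read as $y$.

\begin{definition}\label{def:masked}
A \emph{masked measurement} is specified by a query $A$, a pointer, and a noise density $p$. It draws $\xi\sim p$, applies $\III^{S_A+\xi I}$, releases the outcome $y$, and discards $\xi$.
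\end{definition}

We let the analyst choose the query, the pointer and an $\eps_0$-noise in every round, as functions of the history $h=(y_1,\dots,y_t)$. Fix a database $\rho$ and a register $i$. We compare two experiments.

\begin{itemize}[topsep=2pt]
\item The \emph{real mechanism} performs the masked measurements on $\rho$. Let $\hat\omega_h$ be its unnormalized state after history $h$, and let $\omega_h=\tr_i\hat\omega_h$.
\item The \emph{oracle mechanism} starts from $\tr_i\rho$, and uses $S'_A=\frac12I+\sum_{j\ne i}A^{(j)}$ in place of $S_A$. Let $\sigma_h$ be its unnormalized state after history $h$.
\end{itemize}

The history $h$ has probability $\tr\omega_h$ in the first experiment and $\tr\sigma_h$ in the second. Two neighbors that differ in register $i$ have the same oracle.

\subsection{Relating the real and oracle mechanisms}

Fix a history $h$, and write $\omega=\omega_h$ and $\sigma=\sigma_h$. Let $A$ be the next query, and let $A-\frac12I=\sum_aaR_a$ be the spectral decomposition, so $|a|\le\frac12$. Put $\omega^a=\tr_i(R_a^{(i)}\hat\omega_hR_a^{(i)})$. Then $\omega^a\succeq0$ and $\sum_a\omega^a=\omega$.

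\begin{lemma}\label{lem:shift}
For every outcome $y$,
\[
\omega_{hy}=\int p(\zeta)\,\III_y^{S'_A+\zeta I}\Bigl(\sum_a\ell_a(\zeta)\,\omega^a\Bigr)d\zeta,
\qquad
\sigma_{hy}=\int p(\zeta)\,\III_y^{S'_A+\zeta I}(\sigma)\,d\zeta .
\]
\end{lemma}

\begin{proof}
The second identity is the definition of the oracle. For the first, note that $V_{S_A+\xi I}=\sum_aV_{S'_A+(a+\xi)I}\otimes R_a$. Tracing out register $i$ removes the cross terms between different values of $a$. Thus $\omega_{hy}=\sum_a\int p(\xi)\,\III_y^{S'_A+(a+\xi)I}(\omega^a)\,d\xi$. Substitute $\zeta=a+\xi$.
\end{proof}

So the only effect of register $i$ is to reweight the pieces $\omega^a$. These pieces need not commute with each other or with $\sigma$. The next lemma shows that they can still be treated like the outcomes of a classical random variable. It is important that the probability vectors in it do not depend on the weights.

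\begin{lemma}\label{lem:reweight}
Let $\lambda>1$ and $\sigma\succeq0$, and let $\omega=\sum_a\omega^a$ be a finite sum with $\omega^a\succeq0$. There are probability vectors $(\pi_a)_a$ and $(\pi'_*,(\pi'_a)_a)$ such that, for all positive numbers $\ell_a$,
\begin{align}
Q_\lambda\Bigl(\sum_a\ell_a\omega^a\,\Big\|\,\sigma\Bigr)&\le Q_\lambda(\omega\|\sigma)\sum_a\pi_a\ell_a^\lambda,\label{eq:fwd}\\
Q_\lambda\Bigl(\sigma\,\Big\|\,\sum_a\ell_a\omega^a\Bigr)&\le Q_\lambda(\sigma\|\omega)\Bigl(\pi'_*+\sum_a\pi'_a\ell_a^{-\lambda}\Bigr).\label{eq:bwd}
\end{align}
\end{lemma}

\begin{proof}
We first show that for any finite sum $X=\sum_jX_j$ with $X_j\succeq0$, there is a probability vector $\pi$ such that
\begin{equation}\label{eq:core}
\tr\Bigl[\Bigl(\sum_jc_jX_j\Bigr)^\lambda\Bigr]\le\tr(X^\lambda)\sum_j\pi_jc_j^\lambda\qquad\text{for all }c_j\ge0.
\end{equation}
Let $B$ be the block row $(X_1^{1/2},X_2^{1/2},\dots)$, let $G=B^\dagger B$, and let $\Lambda=\bigoplus_jc_jI$. The matrix $\sum_jc_jX_j=B\Lambda B^\dagger$ has the same nonzero eigenvalues as $\Lambda^{1/2}G\Lambda^{1/2}$. By Fact~\ref{fact:lt}, the left side of \eqref{eq:core} is at most $\sum_jc_j^\lambda g_j$, where $g_j\ge0$ is the trace of the $j$th diagonal block of $G^\lambda$. Since $\sum_jg_j=\tr G^\lambda=\tr X^\lambda$, this proves \eqref{eq:core}.

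In each of the two claims we may assume that the right side is finite. Inequality \eqref{eq:fwd} is then \eqref{eq:core} with $X_a=\sigma^{-r/2}\omega^a\sigma^{-r/2}$.

For \eqref{eq:bwd}, restrict to the support of $\omega$. Suppose that $Y_j\succeq0$, that $Y=\sum_jY_j$ is invertible, and that $c_j>0$. The matrix $\sum_j\left(\begin{smallmatrix}c_j&1\\1&1/c_j\end{smallmatrix}\right)\otimes Y_j$ is positive semidefinite. Taking its Schur complement gives
\[
\Bigl(\sum_jc_jY_j\Bigr)^{-1}\preceq\sum_jc_j^{-1}\,Y^{-1}Y_jY^{-1}.
\]
For $t>0$, apply this to the pieces $\omega^a$ with weights $\ell_a$, and one further piece $tI$ with weight $1$:
\[
\Bigl(tI+\sum_a\ell_a\omega^a\Bigr)^{-1}\preceq t(\omega+tI)^{-2}+\sum_a\ell_a^{-1}(\omega+tI)^{-1}\omega^a(\omega+tI)^{-1}.
\]
Now integrate, using $x^{-r}=\frac{\sin\pi r}\pi\int_0^\infty(x+t)^{-1}t^{-r}dt$. We get
\[
\Bigl(\sum_a\ell_a\omega^a\Bigr)^{-r}\preceq W_*+\sum_a\ell_a^{-1}W_a,
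\]
where $W_*,W_a\succeq0$ do not depend on the weights, and $W_*+\sum_aW_a=\omega^{-r}$. Multiply on both sides by $\sigma^{1/2}$. The map $X\mapsto\tr X^\lambda$ is monotone on positive semidefinite matrices, so \eqref{eq:bwd} follows from \eqref{eq:core} with $X_j=\sigma^{1/2}W_j\sigma^{1/2}$.
\end{proof}

\begin{theorem}\label{thm:composition}
Consider $k$ adaptively chosen masked measurements, each using an $\eps_0$-noise.
\begin{enumerate}[label=(\alph*),itemsep=0pt,topsep=2pt]
\item If every noise density has an $\eps_0$-Lipschitz logarithm, then the interaction is $(k\eps_0,0)$-DP.
\item If $\delta\in(0,1)$ and $2\eps_0\sqrt{k\ln(3/\delta)}\le\eps\le1$, then the interaction is $(\eps,\delta)$-DP.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\rho,\rho'$ be neighbors that differ in register $i$. Let $P,P'$ be the laws of their transcripts, and let $O$ be the law under their common oracle.

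(a) Here $e^{-\eps_0/2}\le\ell_a\le e^{\eps_0/2}$. By Lemma~\ref{lem:shift} and induction, $e^{-t\eps_0/2}\sigma_h\preceq\omega_h\preceq e^{t\eps_0/2}\sigma_h$ for histories of length $t$. The same holds for $\rho'$. Taking traces gives $P(h)\le e^{k\eps_0/2}O(h)\le e^{k\eps_0}P'(h)$.

(b) For fixed $\zeta$, the map $\bigoplus_y\III_y^{S'_A+\zeta I}$ is a channel. By Lemma~\ref{lem:shift} and Fact~\ref{fact:dpi}, followed by \eqref{eq:fwd} and \eqref{eq:noise},
\[
\sum_yQ_\lambda(\omega_{hy}\|\sigma_{hy})\le\int p(\zeta)\,Q_\lambda\Bigl(\sum_a\ell_a(\zeta)\omega^a\,\Big\|\,\sigma_h\Bigr)d\zeta\le\kappa\,Q_\lambda(\omega_h\|\sigma_h).
\]
Using \eqref{eq:bwd} and $\kappa\ge1$, the same bound holds with the two arguments exchanged. Initially the two states are equal and $Q_\lambda=1$. Iterate over the $k$ rounds, and apply Fact~\ref{fact:dpi} to the trace. This gives
\[
\sum_hP(h)^\lambda O(h)^{1-\lambda}\le\kappa^k
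\qquad\text{and}\qquad
\sum_hO(h)^\lambda P'(h)^{1-\lambda}\le\kappa^k.
\]
Let $L=\ln(3/\delta)$ and $\lambda=1+4L/\eps\ge5$. Then $\lambda(\lambda+1)\le2(\lambda-1)^2$, so $\kappa^k\le e^L$. By Markov's inequality,
\[
\Pr_{h\sim P}\bigl[P(h)>e^{\eps/2}O(h)\bigr]\le\kappa^ke^{-(\lambda-1)\eps/2}\le e^{-L}=\delta/3,
\]
and likewise for the pair $(O,P')$. Therefore every event $\mathcal E$ satisfies
\[
P(\mathcal E)\le e^{\eps/2}O(\mathcal E)+\delta/3\le e^\eps P'(\mathcal E)+(1+e^{1/2})\delta/3\le e^\eps P'(\mathcal E)+\delta.\qedhere
\]
\end{proof}

\subsection{Accuracy of the masked Gaussian mechanism}

Privacy holds for every pointer. For accuracy we need pointers that turn slowly. A pointer has \emph{width $w$} if $\Phi$ extends holomorphically to the strip $|\operatorname{Im}z|\le w$, with values in the complexification of $\KKK$, and $\|\Phi(z)\|\le2$ on this strip. The next lemma says that such pointers keep adaptively chosen queries concentrated. It is proved in Appendix~\ref{app:conc}.

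\begin{lemma}\label{lem:conc}
Let $q\ge1$ be an integer. Suppose that a product database undergoes at most $k$ adaptively chosen masked measurements of width $w$, and that the analyst then names a query $A$. If $S_A$ is now measured exactly, then with probability at least $1-e^{-q}$ the result differs from $\mu_A$ by at most
\[
\Delta(k,w,q):=\frac{30\,n\sqrt{q(k+q)}}w+12\sqrt{nq}.
\]
The probability is over the entire experiment.
\end{lemma}

\begin{theorem}\label{thm:gauss}
Let $\eps\in(0,1]$ and $\alpha,\beta,\delta\in(0,1)$, and let $q=\lceil\ln(3k/\beta)\rceil$. In every dimension there is an $(\alpha,\beta)$-accurate, $(\eps,\delta)$-DP mechanism for $k$ adaptive counting queries with
\[
n=O\left(\frac{\sqrt{kq\ln(3/\delta)}}{\eps\alpha}+\frac{q\sqrt{k+q}}{\alpha^2}\right).
\]
\end{theorem}

\begin{proof}
Use centered Gaussian noise with standard deviation $b=2\sqrt{k\ln(3/\delta)}/\eps$. Privacy follows from Theorem~\ref{thm:composition}(b).

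Let $w=\sqrt n\,(k+q)^{1/4}$. The pointer lives in $L^2(\R)$, and $\Phi(x)$ is the function $v\mapsto(2\pi w^2)^{-1/4}e^{-(v-x)^2/4w^2}$. It has width $w$, since $\|\Phi(z)\|^2=e^{(\operatorname{Im}z)^2/2w^2}$. The outcome $y$ is the position $v$ rounded to the nearest point of $\{0,\dots,n\}$, and the answer is $y/n$.

In each round, $v$ is distributed as the result of an exact measurement of the count, plus an independent centered Gaussian of variance $b^2+w^2$. By Lemma~\ref{lem:conc}, with probability at least $1-3e^{-q}$,
\[
|y-\mu_{A_t}|\le\Delta(k,w,q)+\sqrt{2q}\,(b+w)+\tfrac12\le b\sqrt{2q}+44\sqrt{nq}\,(k+q)^{1/4}.
\]
For the stated $n$ this is at most $\alpha n$. A union bound over the rounds completes the proof.
\end{proof}

\section{Answering many queries in bounded dimension}\label{sec:sparse}

We now build a quantum version of the sparse vector technique \citep{DNRRV09,HR10}. It receives up to $M$ pairs $(A_t,\theta_t)$, and decides whether the true mean $\mu_t:=\mu_{A_t}$ is above the threshold $\theta_t$. Its cost is governed by the number $K$ of positive answers.

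\subsection{Setup and definitions}

Let $\eps\in(0,1]$ and $0<\delta\le\beta\le1/10$. Set
\begin{gather*}
K'=30K+\lceil120\ln(16/\delta)\rceil,\qquad q=\lceil2\ln(128M/\delta)\rceil,\\
b=\max\Bigl\{\tfrac{12}\eps\sqrt{K'\ln(6/\delta)},\ 20\sqrt{nq}\,(K'+q)^{1/4}\Bigr\},\qquad w=\frac b{2\sqrt q}.
\end{gather*}
Since $K'\ge625$, we have $b\ge100\sqrt{nq}$. Hence
\begin{equation}\label{eq:margin}
\Delta(K',w,q)+1\le0.15b+0.12b+0.01b<b/2.
\end{equation}
Let $G$ be the standard normal distribution function, and put $\varphi(x)=\frac\pi2G(x/w)$.

\begin{algorithm}[ht]
\caption{Masked sparse vector}\label{alg:sv}
For $t=1,\dots,M$:
\begin{enumerate}[itemsep=0pt,topsep=2pt]
\item Receive $(A_t,\theta_t)$, and draw a secret $\xi_t$ from the Laplace density $p(\xi)=\frac1{2b}e^{-|\xi|/b}$.
\item Let $B=S_{A_t}+(\xi_t-\theta_t)I$. Apply the test with Kraus operators $\cos\varphi(B)$ for the outcome $\bot$ and $\sin\varphi(B)$ for the outcome $\top$. Release the outcome.
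\item Halt if $\top$ has been released $K$ times.
\end{enumerate}
\end{algorithm}

Each test is a masked measurement, with pointer $\Phi(x)=(\cos\varphi(x-\theta_t),\sin\varphi(x-\theta_t))$. This pointer has width $w$. Indeed, for $|\operatorname{Im}z|\le1$ we have $|\operatorname{Im}G(z)|\le\frac1{\sqrt{2\pi}}\int_0^1e^{v^2/2}dv<\frac12$, so on the strip $\|\Phi\|^2=\cosh(2\operatorname{Im}\varphi)\le\cosh\frac\pi2<4$. Also, $G(-x)\le\frac12e^{-x^2/2}$ for $x\ge0$, and therefore
\begin{equation}\label{eq:tail}
\sin^2\varphi(-x)=\cos^2\varphi(x)\le e^{-q}\qquad\text{for }x\ge b/2.
\end{equation}

\paragraph{The hybrid mechanism.} Fix an analyst and neighboring product databases $\rho,\rho'$. Throughout, $\mu_t$ denotes the true mean under $\rho$, \emph{even when the input is $\rho'$}. Let $c_t=\theta_t-\mu_t-b$. After $\xi_t$ is drawn, declare round $t$ \emph{active} with probability
\[
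\chi_t(\xi_t)=\min\{1,e^{2(\xi_t-c_t)/b}\}.
\]
The hybrid follows Algorithm~\ref{alg:sv} in active rounds. In inactive rounds it releases $\bot$ and does not touch the registers. It also halts after the $K'$th active round. If it halts for this reason with fewer than $K$ answers $\top$, we say that it \emph{overflows}.

Call round $t$ \emph{low} if $\xi_t<c_t$, and \emph{high} if $\xi_t\ge c_t+2b$. Every inactive round is low. A \emph{surprise} is the outcome $\top$ in a low round, or $\bot$ in a high round.

\subsection{Relating the real and hybrid mechanisms}

\begin{lemma}\label{lem:hybrid}
The hybrid has the following properties.
\begin{enumerate}[label=(\alph*),itemsep=0pt,topsep=2pt]
\item Its transcripts on $\rho$ and $\rho'$ satisfy the $(\eps,\delta/2)$-DP inequality.
\item Run it on $\rho$ or $\rho'$ for $t-1$ rounds, and perform the test in round $t$ whether or not that round is active. The probability that round $t$ is reached and gives a surprise is at most $2e^{-q}$.
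\item On either input, it overflows with probability at most $\delta/16+2Me^{-q}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) An equivalent way to run round $t$ is to declare it active with probability $\int\chi_tp$, and only then draw $\xi_t$. In an active round, $\xi_t$ has density proportional to $\chi_tp$, whose logarithm is $(3/b)$-Lipschitz. An analyst who knows $\rho$ can make the decision on its own and answer the inactive rounds on its own. So the hybrid is an interaction of one randomized analyst, the same for both inputs, with at most $K'$ masked measurements. Pad to exactly $K'$ measurements using constant pointers, and apply Theorem~\ref{thm:composition}(b) with $\eps_0=3/b$.

(b) By the same description, Lemma~\ref{lem:conc} applies to the query $A_t$. (If round $t$ is not reached, take the zero query.) The true means under $\rho$ and $\rho'$ differ by at most $1$. By \eqref{eq:margin}, an exact measurement of $S_{A_t}$ would give a value $x$ with $|x-\mu_t|>b/2$ with probability at most $e^{-q}$. The outcome of the test is distributed as if we measured $x$ and then answered $\top$ with probability $\sin^2\varphi(x+\xi_t-\theta_t)$. When $|x-\mu_t|\le b/2$, the argument is at most $-b/2$ in a low round and at least $b/2$ in a high round. By \eqref{eq:tail}, a surprise then has probability at most $e^{-q}$.

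(c) Since $\ln p$ is $(1/b)$-Lipschitz,
\[
\int_{-\infty}^{c_t}\chi_tp\le b\,p(c_t)\le\Pr[\xi_t\ge c_t]
\qquad\text{and}\qquad
\Pr[\xi_t\ge c_t+2b]\ge e^{-2}\Pr[\xi_t\ge c_t].
\]
So, given the entire past, an active round is high with probability at least $e^{-2}/2>1/15$. An overflow requires either a surprise, or fewer than $K\le K'/30$ high rounds among $K'$ active rounds. By (b), the first event has probability at most $2Me^{-q}$. By the Chernoff bound, the second has probability at most $e^{-K'/120}\le\delta/16$.
\end{proof}

\begin{lemma}\label{lem:close}
On each of $\rho$ and $\rho'$, the transcripts of Algorithm~\ref{alg:sv} and of the hybrid are within total variation distance $\delta/8$.
\end{lemma}

\begin{proof}
Define a \emph{truncated} mechanism. It performs the test in every round, but it also draws the activity flags and halts after the $K'$th active round. It agrees with Algorithm~\ref{alg:sv} unless it overflows.

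Let $\mathcal R_t$ and $\mathcal H_t$ be the channels describing round $t$ of the truncated and hybrid mechanisms. They act on the registers and on a classical record of answers and flags, and they do nothing once the mechanism has halted. We have
\[
\mathcal R_M\cdots\mathcal R_1-\mathcal H_M\cdots\mathcal H_1=\sum_{t=1}^M\mathcal R_M\cdots\mathcal R_{t+1}(\mathcal R_t-\mathcal H_t)\mathcal H_{t-1}\cdots\mathcal H_1 .
\]
Channels do not increase the trace norm, so it suffices to bound $\mathcal R_t-\mathcal H_t$ on the state of the hybrid. The two channels differ only when round $t$ is inactive. Fix the record and the value of $\xi_t$ in such a round. Let $\omega$ be the unnormalized state, and let $v=\tr(\omega\sin^2\varphi(B))$. By Fact~\ref{fact:gentle}, the two outputs differ in trace norm by at most $2\sqrt{v\tr\omega}+v\le3\sqrt{v\tr\omega}$.

Sum over records and integrate over $\xi_t$. The total of $\tr\omega$ is at most $1$. Inactive rounds are low, so the total of $v$ is at most $2e^{-q}$ by Lemma~\ref{lem:hybrid}(b). By Cauchy--Schwarz, the $t$th term has trace norm at most $3\sqrt{2e^{-q}}$.

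Hence the records of the two mechanisms are within total variation distance $3Me^{-q/2}$. In particular, their overflow probabilities differ by at most this amount. By Lemma~\ref{lem:hybrid}(c), the distance in the statement is at most $\delta/16+2Me^{-q}+6Me^{-q/2}\le\delta/8$.
\end{proof}

\subsection{Privacy and accuracy}

\begin{theorem}\label{thm:sv}
Algorithm~\ref{alg:sv} is $(\eps,\delta)$-DP on product databases. Let $\Gamma=b\,(1+\ln(2M/\beta))$. On every product database, with probability at least $1-\beta$, every answer $\top$ has $\mu_t\ge\theta_t-\Gamma$ and every answer $\bot$ has $\mu_t\le\theta_t+\Gamma$.
\end{theorem}

\begin{proof}
Pass from the algorithm on $\rho$ to the hybrid on $\rho$, then to the hybrid on $\rho'$, and finally to the algorithm on $\rho'$. By Lemmas~\ref{lem:hybrid}(a) and~\ref{lem:close}, this loses a factor $e^\eps$ and an additive term of at most $\delta/8+\delta/2+e\delta/8<\delta$.

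For accuracy, consider the hybrid on $\rho$. All its answers are correct if there is no surprise and $|\xi_t|\le b\ln(2M/\beta)$ in every round. This fails with probability at most $2Me^{-q}+\beta/2$. By Lemma~\ref{lem:close}, the algorithm errs with probability at most $2Me^{-q}+\beta/2+\delta/8\le\beta$.
\end{proof}

The standard reduction to online learning, given in Appendix~\ref{app:mw}, now yields our second mechanism.

\begin{theorem}\label{thm:pmw}
Let $d\ge2$, $\eps,\alpha\in(0,1]$ and $0<\delta\le\beta\le1/10$. Let $K=\lfloor16\ln d/\alpha^2\rfloor+1$ and $k\ge K$. There is an $(\alpha,\beta)$-accurate mechanism for $k$ adaptive counting queries that is $(\eps,\delta)$-DP on product databases, with
\[
n=O\left(\frac{\log\frac k\beta\,\sqrt{(K+\log\frac1\delta)\log\frac1\delta}}{\eps\alpha}
+\frac{\log^2\frac k\beta\,\log\frac k\delta\,\sqrt{K+\log\frac k\delta}}{\alpha^2}\right).
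\]
\end{theorem}

When $k<K$ we use Theorem~\ref{thm:gauss} instead. Together, the two theorems give Theorem~\ref{thm:intro-rate}.

\appendix
\section*{Appendices}

\section{Additional proofs for the positive results}

\subsection{Proof of Lemma~\ref{lem:conc}}\label{app:conc}

Let $\eta=12q(k+q)/w^2$. If $\eta>1$ then $\Delta>n$, and there is nothing to prove. So assume $\eta\le1$.

Purify each $\rho_i$ to a vector $\psi_i$. The measurements act trivially on the purifying systems. Let $P_i$ be the projector onto $\psi_i$, let $N_i=I-P_i$, and let $N=\sum_iN_i$. The operator $N$ counts the registers that have left their initial state. We write $\langle\cdot\rangle$ for the expectation at the end of the interaction, averaged over histories.

\paragraph{Step 1: a fixed set of registers.} Fix $T\subseteq[n]$ with $|T|\le q$, and let $F=\prod_{i\in T}(\eta P_i+N_i)$. Initially $F$ has expectation $\eta^{|T|}$.

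Consider one measurement, with query $A'$ and noise value $\xi$. Let $V=V_{S_{A'}+\xi I}$, and put
\[
D=F^{1/2}\Bigl(\sum_{i\in T}A'^{(i)}\Bigr)F^{-1/2}.
\]
Each summand has norm at most $\eta^{-1/2}$ after conjugation. Hence $\|D\|\le uw$, where $u=q/(w\sqrt\eta)$. Note that $u^2=\frac q{12(k+q)}\le\frac1{12}$.

Both $V$ and $F$ preserve the eigenspaces of $\xi I+\sum_{i\notin T}A'^{(i)}$. On the eigenspace with eigenvalue $x$, Taylor expansion gives
\[
(I\otimes F^{1/2})\,V\,F^{-1/2}=\sum_{j\ge0}\frac{\Phi^{(j)}(x)}{j!}\otimes D^j .
\]
By Cauchy's estimates, the $j$th term has norm at most $2u^j$. The term $j=0$ is an isometry. Its range is orthogonal to that of the term $j=1$, because a curve of real unit vectors satisfies $\langle\Phi(x),\Phi'(x)\rangle=0$. The sum therefore has norm at most $\sqrt{1+4u^2}+4u^2\le e^{6u^2}$. Equivalently,
\[
V^\dagger(I\otimes F)V\preceq e^{12u^2}F.
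\]
This holds for every query and noise value. So, given any history, the next measurement multiplies the expectation of $F$ by at most $e^{12u^2}$. Since $12ku^2\le q$,
\begin{equation}\label{eq:setT}
\Bigl\langle\prod_{i\in T}N_i\Bigr\rangle\le\langle F\rangle\le e^q\eta^{|T|}.
\end{equation}

\paragraph{Step 2: moments of $N$.} For $j\le q$, expand $N^j$ and apply \eqref{eq:setT}:
\[
\langle N^j\rangle\le e^q\sum_{i_1,\dots,i_j}\eta^{|\{i_1,\dots,i_j\}|}\le e^q(n\eta+q)^j .
\]
The second inequality holds because each successive index either repeats one of fewer than $q$ earlier indices, or is new and contributes a factor $\eta$. By the binomial theorem, $\langle(N+qI)^q\rangle\le e^q(n\eta+2q)^q$.

\paragraph{Step 3: moments of the count.} For any query $A$, let $X_i=A^{(i)}-\tr(A\rho_i)I$, and let $X=\sum_iX_i=S_A-\mu_AI$. Then $\|X_i\|\le1$ and $P_iX_iP_i=0$. As in \citet{COPW26}, write $X=X_-+X_0+X_+$, where
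\[
X_-=\sum_iP_iX_iN_i,\qquad X_0=\sum_iN_iX_iN_i,\qquad X_+=X_-^\dagger .
\]
These operators change the eigenvalue of $N$ by $-1$, $0$ and $+1$, respectively. If $Nv=jv$, then $\|X_-v\|$ and $\|X_0v\|$ are both at most $\sum_i\|N_iv\|\le\sqrt{nj}\,\|v\|$. Taking adjoints gives $\|X_+v\|\le\sqrt{n(j+1)}\,\|v\|$.

Expand $X^q$ into $3^q$ products. Each product has norm at most $(n(j+q))^{q/2}$ on the eigenspace $N=j$, and it maps different eigenspaces to orthogonal subspaces. By the triangle inequality,
\[
X^{2q}\preceq(9n)^q(N+qI)^q .
\]
The right side does not depend on $A$. So even for an adaptively chosen query,
\[
\langle X^{2q}\rangle\le\bigl(9en(n\eta+2q)\bigr)^q\le e^{-q}\Delta^{2q},
\]
where we used $108e^2\le30^2$ and $18e^2\le12^2$. Markov's inequality proves the lemma.\qed

\subsection{Proof of Theorem~\ref{thm:pmw}}\label{app:mw}

We use the reduction of \citet{HR10}, with the matrix learner of \citet{ACHKN18}. Run Algorithm~\ref{alg:sv} with the given $K$ and with $M=2(k+K)$. For the stated $n$, the error in Theorem~\ref{thm:sv} satisfies $\Gamma\le\alpha n/4$.

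Maintain a hypothesis state $\tau$, initially $I/d$. Given a query $A$, submit the pair $(B,\,n(\tr(B\tau)+3\alpha/4))$ first for $B=A$ and then for $B=I-A$. If both answers are $\bot$, output $\tr(A\tau)$. As soon as an answer is $\top$, replace $\tau$ by the state proportional to $\exp(\ln\tau+\frac\alpha4B)$, and process $A$ again. If Algorithm~\ref{alg:sv} has halted, answer $0$. This procedure makes at most $M$ tests. It accesses the database only through Algorithm~\ref{alg:sv}, so it is private.

Let $\bar\rho=\frac1n\sum_i\rho_i$, and suppose that all tests are answered correctly in the sense of Theorem~\ref{thm:sv}. Two answers $\bot$ imply $|\tr(A\tau)-\tr(A\bar\rho)|\le\alpha$. An answer $\top$ implies $\tr(B\bar\rho)-\tr(B\tau)\ge\alpha/2$. In the latter case, by the Golden--Thompson inequality, the update changes the relative entropy $\tr\bar\rho(\ln\bar\rho-\ln\tau)$ by at most
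\[
\ln\tr\bigl(\tau e^{\alpha B/4}\bigr)-\frac\alpha4\tr(B\bar\rho)\le\frac\alpha4\bigl(\tr(B\tau)-\tr(B\bar\rho)\bigr)+\frac{\alpha^2}{16}\le-\frac{\alpha^2}{16}.
\]
The relative entropy is nonnegative and starts at no more than $\ln d$. Hence there are fewer than $K$ updates, and all $k$ queries are answered accurately.\qed

\section{Comparison to the classical lower bounds}\label{app:lower}

Restrict any $(\alpha,\beta)$-accurate mechanism to diagonal queries and to databases $\ket{x_1,\dots,x_n}$ in the standard basis. This gives a classical mechanism on the domain $[d]$, with the same privacy, which is accurate for the empirical means of every sample.

This classical mechanism is also accurate for population means. Indeed, let $\mathcal D$ be a distribution on $[d]$. By linearity, running the mechanism on $n$ independent draws from $\mathcal D$ is the same as running it on the product database $(\sum_x\mathcal D(x)\ket x\bra x)^{\otimes n}$. The following published lower bounds therefore apply in our model, for $\alpha$ below an absolute constant.

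\paragraph{Large dimension.} \citet{SU16} show that releasing the $k$ one-way marginals of a database over $\{0,1\}^k$, with expected average error $\alpha$ and under $(\eps,\delta)$-DP, requires
\[
n=\Omega\bigl(\sqrt{k\log(1/\delta)}/(\eps\alpha)\bigr),
\]
provided that $\eps\le1$ and $2^{-\Omega(n)}\le\delta\le n^{-1-\Omega(1)}$. \citet{NSSSU18} show that answering $k$ adaptive queries within $\alpha$ of both their empirical and their population means, with high probability, requires $n=\Omega(\sqrt k/\alpha^2)$ on a sufficiently large domain. These match the two terms of Theorem~\ref{thm:gauss}.

\paragraph{Many queries.} \citet{LT25} treat the range in which $k$ is large compared with $\log d$ and $1/\alpha$, and $d$ is large compared with $\log k$ and $1/\alpha$. They prove
\[
n=\Omega\left(\frac{\log k\sqrt{\log d\,\log(1/\delta)}}{\eps\alpha^2}\right)
\qquad\text{and}\qquad
n=\Omega\left(\frac{\log k\sqrt{\log d}}{\alpha^3\log(1/\alpha)}\right).
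\]
The first bound is for $(\eps,\delta)$-DP query release, with $\delta$ in the range of their theorem. The second is for mechanisms that are accurate on both the sample and the population except with probability $o(\alpha)$. These match the two terms of Theorem~\ref{thm:pmw}.

Taking $\beta$ polynomially small in $\alpha/k$ meets the requirements on the failure probability, and costs our upper bounds only logarithmic factors. There is no conflict with the smaller sample complexity obtained by \citet{GLL26} for classical adaptive data analysis. Their guarantee is for identically distributed records, whereas ours covers every product database.

\end{document}
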